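\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\seg}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sig}{sig}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the complementary series of real classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

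\begin{abstract}
We determine which irreducible standard modules of $\Sp(2n,\R)$, $\RO(p,q)$, $\RU(p,q)$, $\Sp(p,q)$ and $\RO^*(2n)$ are unitary, in every parabolic rank and for all tempered inducing data. The answer consists of a parity rule, inequalities between pairs of exponents, and conditions in parabolic rank one, which are known from the work of Baldoni-Silva and Knapp.
\end{abstract}

\maketitle

\section{Introduction}

To find the unitary dual of a real reductive group, one has to decide which Langlands quotients are unitary. The oldest part of this problem concerns the \emph{complementary series}, that is, the standard modules that are both irreducible and unitary. Their systematic study goes back to Knapp and Stein (\cite{KS71}). For general linear groups and for complex classical groups they are known, as is the whole unitary dual, by the work of Vogan (\cite{Vog86}) and Barbasch (\cite{Bar89}).

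For the other classical groups there are partial answers. Baldoni-Silva and Knapp (\cite{BK86}) settled parabolic rank one. In parabolic rank two, Knapp and Speh (\cite{KSp83}) treated $\mathrm{SU}(N,2)$, where they found chains of unitary triangles reaching far from the origin; see also \cite{BK89}. In arbitrary rank, Lapid, Mui\'c and Tadi\'c (\cite{LMT04}) classified the generic unitary representations of quasi-split classical groups, and Barbasch (\cite{Bar10}) the spherical ones of split classical groups. Any single parameter can be tested by the algorithm of \cite{ALTV20}, and there is a Hodge-theoretic criterion (\cite{DV23}). These do not describe the unitary set, and we know of no published description in arbitrary rank for non-generic inducing data.

We give such a description for all real classical groups. Let $G$ be $\Sp(2n,\R)$ or $\RO(p,q)$ with $D=\R$, or $\RU(p,q)$ with $D=\BC$, or $\Sp(p,q)$ or $\RO^*(2n)$ with $D=\BH$. Let $\nu$ be the character $|\det|$ of $\GL_k(\R)$, the character $|\det|^2$ of $\GL_k(\BC)$, or the reduced norm of $\GL_k(\BH)$. By a standard reduction (\cite[Chapter XVI]{Kna86}), we only consider real infinitesimal characters. The discrete series $\delta_c$ of the groups $\GL_k(D)$ are then indexed by the following \emph{nodes} $c$.
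\begin{itemize}
\item If $D=\BC$, then $c\in\frac12\Z$ and $\delta_c(z)=(z/|z|)^{2c}$.
\item If $D=\BH$, then $c\in\frac12\Z_{>0}$ and $\delta_c$ is the $2c$-dimensional representation of $\BH^\times$. We call $c=\frac12$ the \emph{special node}.
\item If $D=\R$, then either $c\in\frac12\Z_{>0}$ and $\delta_c$ is the discrete series of $\GL_2(\R)$ with infinitesimal character $(c,-c)$, or $c\in\{0^+,0^-\}$ and $\delta_c$ is the trivial or the sign character of $\R^\times$.
\end{itemize}
Put $h_c=1$ for the special node and $h_c=\frac12$ for all other nodes. Put $d(c,c')=|c-c'|$, except that $d(0^+,0^-)=1$. Nodes at distance $\frac12$ are \emph{neighbors}. The product $\delta_c\nu^s\times\delta_{c'}\nu^{s'}$ is reducible exactly when $|s-s'|$ lies in
\begin{equation}\label{eq:W}
W(c,c')=\begin{cases}
d(c,c')+1+2\Z_{\ge0}&\text{if }c,c'\in\{0^+,0^-\},\\
\big(d(c,c')+1+\Z_{\ge0}\big)\setminus\{c+c'\}&\text{if }D=\BH,\\
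d(c,c')+1+\Z_{\ge0}&\text{otherwise.}
\end{cases}
\end{equation}

Call an irreducible tempered representation $\sigma$ \emph{basic} if it is not of the form $\delta_c\rtimes\sigma'$. Every standard module can be written as
\begin{equation}\label{eq:X}
X=\delta_{c_1}\nu^{s_1}\times\cdots\times\delta_{c_r}\nu^{s_r}\rtimes\sigma,\qquad s_i\geq0,\quad \sigma\text{ basic}.
\end{equation}
If $X$ is irreducible, a small change of the $s_i$ affects neither irreducibility nor unitarity. So we may assume that $X$ is in \emph{general position}: none of the numbers $s_i$ and $s_i\pm s_j$ ($i\neq j$) lies in $\frac12\Z$.

\begin{defn}\label{def:marks}
A factor $\delta_c\nu^s$ of $X$ is \emph{small} if $s<h_c$, \emph{medium} if $h_c<s<h_c+\frac12$, and \emph{large} if $s>h_c+\frac12$. We place \emph{marks}, called zeros and poles, at the nodes. Each mark has a height.
\begin{enumerate}[label=(\roman*)]
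\item A small factor $\delta_c\nu^s$ has a zero at $c$, of height $s$.
\item A factor $\delta_c\nu^s$ has a pole at $c'$, of height $|x|$, for every $x$ with $|x|<h_{c'}$ and $s-x\in W(c,c')$.
\item The representation $\sigma$ has a pole at $c$, of height $0$, if $\delta_c\rtimes\sigma$ is reducible. It has a pole at the special node $c$, of height $\frac12$, if $\delta_c\nu^{s}\rtimes\sigma$ is not unitary for $\frac12<s<1$.
\end{enumerate}
\end{defn}

A small factor has no pole. A factor with $h_c<s<2h_c$, in particular a medium one, has a single pole, which is at $c$ and has height $2h_c-s$. The words ``above'' and ``below'' always compare marks at the same node.

\begin{thm}\label{thm:main}
A standard module $X$ in general position is unitary if and only if the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item Above each pole, there is an even number of marks of small and medium factors.
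\item At each node, the poles of medium factors are above the poles of large factors.
\item Let $i\neq j$ index two factors that are not small. If both are large, then $s_i+s_j<\min W(c_i,c_j)$. If the $j$-th is medium, then $s_i\pm s\notin W(c_i,c_j)$ for $h_{c_j}<s<s_j$.
\item The representation $\delta_{c_i}\nu^{s_i}\rtimes\sigma$ is unitary if the $i$-th factor is large, and also if it is medium and $\sigma$ has no pole at $c_i$.
\end{enumerate}
\end{thm}

The representation $\sigma$ enters only through parabolic rank one, where the answer is given in \cite{BK86} (see also Remark~\ref{rem:even}). Without large factors, (a) is the parity rule of \cite{LMT04}. Large factors, and the constraints between different nodes, do not appear in the generic classification. The theorem says nothing about the Langlands quotients of reducible standard modules, apart from those at the ends of complementary series.

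As an example, take the spherical principal series of $\RO(p,q)$ with $p\geq q+2\geq4$ and $s_1>\cdots>s_q>0$ in general position. Let $\|x\|$ be the distance from $x$ to $\Z$, and let $t_i$ be the distance from $s_i$ to $2\Z+1$. Then $X$ is unitary if and only if
\begin{itemize}
\item $s_1<\frac{p-q}2$, and $s_2<1-\|s_1\|$ in case $s_1>1$;
\item for each $i$, the number of $j$ with $t_i<s_j<1-t_i$ is even.
\end{itemize}

The proof is based on the ``Arthurization'' process that Lo (\cite{Lo26}) applied to $p$-adic representations of bad parity. One induces a unitary representation together with unitary representations of general linear groups, and passes to a constituent whose parameter is closer to an Arthur parameter. Stopping just before the end leaves a minimal counter example. The process has its origins in the work of Tadi\'c (\cite{Tad86}), and a related argument appears in Atobe--M\'inguez (\cite{AM25}). Here the target is a product of Speh representations with small twists, as in the complementary Arthur representations of \cite{HJLLZ25}. Lo excludes his minimal counter examples by $p$-adic derivatives. We use a divisibility property of Vogan's signature characters instead.

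The argument has three steps.
\begin{enumerate}
\item Sufficiency comes from deformations and unitary induction, as in \cite{KSp83,LMT04}.
\item Suppose that the parity rule fails at a pole at $c$. Arthurizing all other factors removes their poles and leaves, in the typical case, one zero $\delta_c\nu^t$ above one pole. If this representation were unitary, its signature character would be divisible by $\delta_c$ on both sides of the pole. The jump across the pole is not divisible by $\delta_c$.
\item A factor can be Arthurized in several ways, and the parity rule must hold for all of them. Comparing two choices gives (b) and (c), and then (d) follows.
\end{enumerate}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:Speh} treats Speh representations and the deformations of Step (1). In \S\ref{sec:red} we reduce the parity rule to minimal counter examples, which are excluded in \S\ref{sec:min}. Step (3) is carried out in \S\ref{sec:proof}.

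\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Representations are Harish-Chandra modules with real infinitesimal character, and $\times$ and $\rtimes$ denote normalized parabolic induction. Let $K$ be a maximal compact subgroup of $G$. The Cartan involution is conjugation by an element of $K$, so all irreducible representations of $G$ are Hermitian. For $\RO(p,q)$, the general results quoted below follow from those for $\SO(p,q)$ by Clifford theory.

A \emph{segment} is a representation $\delta_c\nu^s$, with \emph{node} $c$ and \emph{exponent} $s\in\R$. It is small if $|s|<h_c$. The Langlands data of an irreducible representation of $\GL_k(D)$ form a multiset of segments. A product of irreducible representations has a \emph{Langlands subquotient}, whose data are the union of the data of the factors. The constituents of $\delta_c\nu^s\rtimes\pi$ do not depend on the sign of $s$, and we give factors that are segments a positive exponent.

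\begin{lemma}\label{lem:sep}
Let $\tau_1,\dots,\tau_r$ be irreducible, the infinitesimal character of $\tau_j$ having all its coordinates in $\alpha_j+\Z$. Suppose that $2\alpha_j\notin\Z$, and $\alpha_i\pm\alpha_j\notin\Z$ for $i\ne j$. Let $\pi_0$ be irreducible with coordinates in $\frac12\Z$. Then $\tau_1\times\cdots\times\tau_r\rtimes\pi_0$ is irreducible.
\end{lemma}

\begin{proof}
All integral roots lie in the Levi subgroup, and a standard intertwining operator that involves no integral root is an isomorphism (see \cite{SV80}). Form the standard module with the combined Langlands data. Up to such isomorphisms, its long intertwining operator is induced from that of the Levi subgroup. So the irreducible image of this operator is the given representation.
\end{proof}

A \emph{configuration} is a representation as in Lemma~\ref{lem:sep} in which $\pi_0=\sigma$ is basic and $\alpha_i\pm\alpha_j\notin\frac12\Z$ for $i\neq j$. Its marks are those of $\sigma$ and of the factors that are segments.

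\subsection{Segments}
For $c\neq0^\pm$ we write $\delta_c\nu^s=\seg{a}{b}$, where $a=s+c$ and $b=s-c$. For $D=\R$ we also put $\seg bb=\nu^b\times\sgn\,\nu^b$, and $\chi,\chi'$ stand for $\delta_{0^\pm}$.

Let $\Delta=\delta_c\nu^s$ and $\Delta'=\delta_{c'}\nu^{x}$ with $s-x\in W(c,c')$. We call the pair \emph{simple} if it appears in the following table. Only the pairs $\seg ab,\seg{a'}{b'}$ with $D=\R$ and $a'<b$ are missing.
\[
\begin{array}{c|l|l}
&\Delta\times\Delta'&\ep(\Delta,\Delta')\\ \hline
1&\seg ab\times\seg{a'}{b'},\ \ D=\BC\text{ or }a'\geq b&\seg a{b'}\times\seg{a'}b\\
2&\seg ab\times\seg{a'}{b'},\ \ D=\BH\text{ and }a'<b&\seg a{a'}\times\seg b{b'}-\seg a{b'}\times\seg b{a'}\\
3&\seg ab\times\chi\nu^x&\seg ax\times\chi\,\sgn^{b-x}\nu^b\\
4&\chi\nu^s\times\seg{a'}{b'}&\seg s{b'}\times\chi\,\sgn^{s-a'}\nu^{a'}\\
5&\chi\nu^s\times\chi'\nu^x&\seg sx
\end{array}
\]
For a simple pair, $\Delta\times\Delta'$ has two constituents: the Langlands quotient and the \emph{exchange} $\ep=\ep(\Delta,\Delta')$. In row 2 the formula holds in the Grothendieck group, and the Langlands data of $\ep$ are $\seg a{a'},\seg b{b'}$. In the other rows $\ep$ is an irreducible product of segments. These facts and \eqref{eq:W} concern $\GL_2(\BC)$, $\GL_2(\BH)$ and $\GL_k(\R)$ with $k\le4$; see \cite{SV80,Spe81,BR10}. In each row the lengths of the two parameters differ by one, so $\ep$ is the first layer of the Jantzen filtration (\cite{BB93}).

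Suppose that $h_c<s<2h_c$ and $\Delta'=\Delta\nu^{-2h_c}$. If $c$ is not special, the table gives
\begin{equation}\label{eq:T}
\ep(\Delta,\Delta')=\prod_{c'\text{ neighbor of }c}\delta_{c'}\nu^{s-1/2}.
\end{equation}
If $c$ is special, the Langlands data of $\ep$ are $\delta_1\nu^{s-1/2}$ and $\delta_1\nu^{s-3/2}$.

For $D=\BH$, the poles of $\seg ab$ at the special node come from the numbers
\begin{equation}\label{eq:special}
x=b-n-\tfrac12,\qquad n\in\Z_{\geq1}.
\end{equation}
So there is no such pole if $b<\frac12$. There is one, above $\frac12$, if $\frac12<b<1$, and one, below $\frac12$, if $1<b<\frac32$. If $b>\frac32$ there is one on each side of $\frac12$. At any other node a segment has at most one pole.

\subsection{Tempered representations}
We use the following form of the theory of $R$-groups (\cite{KZ82}) and of the reducibility theorem of \cite{SV80}.
\begin{enumerate}[label=(T\arabic*)]
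\item\label{T1} An irreducible tempered representation $T$ is a summand of $m\rtimes\sigma_0$ for a unique discrete series $\sigma_0$ and a unique product $m$ of representations $\delta_c$. We say that $T$ \emph{involves} the nodes of $m$. The summands have multiplicity one. They are indexed by the sign functions on the set of nodes $c$ of $m$ for which $\delta_c\rtimes\sigma_0$ is reducible. The summands of $\delta_c\rtimes T$ are those whose sign function extends that of $T$.
\item\label{T2} Let $\Gamma$ be $\frac12+\Z$ for odd orthogonal groups, $\frac{p+q-1}2+\Z$ for $\RU(p,q)$, and $\Z$ otherwise. The coordinates of a basic $\sigma$ lie in $\Gamma$. Let $s\geq0$, and assume that $s\leq c$ if $D=\R$ and $c\neq 0^\pm$. If the coordinates of $\delta_c\nu^s$ are not in $\Gamma$, then $\delta_c\nu^s\rtimes\sigma$ is irreducible.
\end{enumerate}
In \ref{T2}, the real root fails the parity condition and no integral complex root changes sign under the Cartan involution. It follows that $\delta_c\nu^{h_c}\rtimes\sigma$ is irreducible if $\sigma$ has a pole at $c$ or if $c$ is special. Also, $\delta_c\rtimes\sigma$ is irreducible for the special node.

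\subsection{Signature characters}
Write $[\pi]$ for the restriction of $\pi$ to $K$. For irreducible $\pi$, let $\sig\pi$ be the positive part minus the negative part of the invariant form. It is a formal sum of $K$-types, defined up to sign, and $\pi$ is unitary if and only if $\sig\pi=\pm[\pi]$. Let $\CN$ be the rational vector space of formal sums of $K$-types, for all groups in the Witt tower of $G$. The following facts are due to Vogan (\cite{Vog81,Vog84}).
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Every element of $\CN$ is uniquely a formal combination of the $[T]$, with $T$ irreducible and tempered.
\item\label{S2} Let $\pi$ be irreducible, and let $\bigoplus_k T_k$ be its standard module with the exponents set to zero. Then $[\pi]=\sum_k[T_k]+\cdots$ and $\sig\pi=\sum_k\pm[T_k]+\cdots$, where the omitted terms have strictly longer infinitesimal character.
\end{enumerate}
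The statements about $[\pi]$ also hold for $\GL_k(D)$. There $[\tau]$ is a polynomial in independent variables $\delta_c$, and it contains the monomial formed by the nodes of the Langlands data of $\tau$. These polynomials act on $\CN$ by induction. By \ref{T1}, multiplication by $\delta_c$ is injective, and every tempered term of an element of $\delta_c\CN$ involves $c$.

\begin{lemma}\label{lem:div}
If $\sigma$ is basic and the polynomial $P$ is not divisible by $\delta_c$, then $P[\sigma]\notin\delta_c\CN$.
\end{lemma}

\begin{proof}
Take a monomial $m$ of $P$ prime to $\delta_c$ and a summand $T$ of $m\rtimes\sigma$. Then $[T]$ occurs in $P[\sigma]$. If $\sigma$ does not involve $c$, neither does $T$, and we are done. Otherwise, as $\sigma$ is basic, $c$ occurs once in $T$ and carries a sign. In an element of $\delta_c\CN$, changing this sign does not change the coefficient. But all terms of $P[\sigma]$ have the same sign at $c$ as $\sigma$.
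\end{proof}

Call a segment \emph{tame} unless $D=\R$ and it is $\seg ab$ with $b>1$.

\begin{lemma}\label{lem:tame}
Let $\Delta$ be tame, and let $\Delta'=\delta_{c}\nu^x$ give a pole of $\Delta$ at $c$. Then the pair is simple and $[\ep(\Delta,\Delta')]$ is not divisible by $\delta_c$. The Langlands data of $\ep(\Delta,\Delta')$ have no segment at $c$, except possibly in row 2 with $c$ not special.
\end{lemma}

\begin{proof}
A pair that is not simple has $D=\R$ and $b\geq a'+1>1$. In row 3 we have $b-x=1$, so the character changes. In rows 1, 4 and 5 the nodes of $\ep$ visibly differ from $c$. In row 2, both $b-b'$ and $a-b'$ exceed $2c$, and $a-a'\neq b-a'$. So one of the two distinct monomials is prime to $\delta_c$. If $2c=1$, the first one is, since $a-a'\geq2$.
\end{proof}

\subsection{Unitarity}
The following facts are standard; see \cite[Chapter XVI]{Kna86}.
\begin{enumerate}[label=(U\arabic*)]
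\item\label{U1} Let $\tau$ be unitary and $\pi$ irreducible. The induced form on $\tau\rtimes\pi$ has signature character $[\tau]\sig\pi$. So $\tau\rtimes\pi$ is unitary if $\pi$ is, and the converse holds if $\tau\rtimes\pi$ is irreducible.
\item\label{U2} The signature character is constant in a connected family of irreducible induced representations. Every constituent of a limit of unitary members is unitary.
\item\label{U3} If a configuration is unitary and $\delta_c\rtimes\sigma$ is reducible, then its Langlands data contain an even number of segments at $c$. Indeed, otherwise the signs on the lowest $K$-types are those of a non-trivial element of the $R$-group.
\end{enumerate}

Let $\pi=\tau_1\times\cdots\times\tau_r\rtimes\sigma$ be a configuration and put $\Pi_t=\delta_c\nu^t\rtimes\pi$. The form on $\Pi_t$ comes from a product of intertwining operators, which move $\delta_c\nu^t$ past each $\tau_j$, reflect it, and move it back. At a given $t_0>0$, at most one of them involves an integral root. So the Jantzen layers of $\Pi_{t_0}$ are induced from the layers of that operator. By \cite[\S3]{Vog84}, the signature characters on the two sides of $t_0$ are
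\begin{equation}\label{eq:cross}
E+O\quad\text{and}\quad E-O,
\end{equation}
where $E$ and $O$ are the signature characters of non-degenerate invariant forms on the even and on the odd layers. We use two consequences.
\begin{enumerate}[label=(U\arabic*),resume]
\item\label{U4} Let $t_0\in\frac12\Z$. If one of the families $\Pi_t$ and $\delta_c\nu^t\rtimes\sigma$ is unitary on both sides of $t_0$, there are no odd layers. Then neither signature character changes at $t_0$.
\item\label{U5} Suppose that $\tau_1$ is a segment and that $\tau_1,\delta_c\nu^{\pm t_0}$ is a simple pair with exchange $\ep$. With a suitable choice of signs, the signature character of $\Pi_t$ jumps at $t_0$ by $2\sig(\ep\times\tau_2\times\cdots\times\tau_r\rtimes\sigma)$.
\end{enumerate}

\section{Speh representations and deformations}\label{sec:Speh}

\subsection{Small Speh representations}
Let $u(c,m)$ be the Speh representation with Langlands data $\delta_c\nu^{(m+1-2k)h_c}$, $1\leq k\leq m$. For $|t|<h_c$ we call $u(c,m)\nu^t$ a \emph{small Speh representation} at $c$, and $u(c,m)\nu^t\times u(c,m)\nu^{-t}$ a \emph{Stein pair}. Stein pairs are unitary, and all their products are irreducible (\cite{Vog86,BR10}). Hence every product of small Speh representations is irreducible.

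\begin{lemma}\label{lem:medium}
Let $\Delta$ be a medium segment at $c$, and let $u$ be a small Speh representation at another node. Then $\Delta\times u$ is irreducible.
\end{lemma}

\begin{proof}
Let $s$ be the exponent of $\Delta$ and put $\Delta'=\Delta\nu^{-2h_c}$. The constituents of $\Delta\times\Delta'$ are $u(c,2)\nu^{s-h_c}$ and $\ep$, where $\ep$ is given by \eqref{eq:T} or equals $u(1,2)\nu^{s-1}$. Both are products of small Speh representations, so $\Delta'\times\Delta\times u$ has length two. If $\Delta\times u$ were reducible, then $\ep\times u$ would be $\Delta'\times\tau$ for an irreducible $\tau$. But its Langlands data have no segment at $c$.
\end{proof}

\subsection{Deformations}

\begin{lemma}\label{lem:moves}
Consider a configuration whose factors are segments and small Speh representations. The following operations do not change whether it is unitary.
\begin{enumerate}[label=(\roman*)]
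\item Moving a zero at $c$ within $(0,h_c)$ without passing a pole. This does not change the signature character.
\item Deleting two zeros at one node with no pole between them.
\item Deleting a zero with no pole below it.
\end{enumerate}
\end{lemma}

\begin{proof}
During (i), the representation stays irreducible by Lemma~\ref{lem:sep}, except perhaps at height $\frac12$ at the special node. There \ref{U4} applies. For (ii), move the zeros to the same height. The result is irreducible, and is induced from a Stein pair and the rest of the configuration. For (iii), move the zero to height $0$, where the representation is still irreducible. In both cases we conclude by \ref{U1}.
\end{proof}

\begin{prop}\label{prop:strip}
Suppose that $X$ satisfies (a), (b) and (c), and satisfies (d) for its medium factors. Then $X$ is unitary if and only if the standard module formed by its large factors and $\sigma$ is unitary.
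\end{prop}

\begin{proof}
Suppose that there is a medium factor at $c$, and take the one, $\delta_c\nu^s$, with the highest pole. By (b), only zeros lie above this pole. By (a), their number is even, so we delete them. Now decrease $s$ to a value just below $h_c$. The product with any other factor stays irreducible. For small factors this holds because no zero is above the pole, and for the others it is (c). At $h_c$, the representation is irreducible if $\sigma$ has a pole at $c$, and otherwise (d) and \ref{U4} apply. So unitarity is unaffected. The top mark at $c$ has become a zero, and the hypotheses still hold.

We may therefore assume that there is no medium factor. Then (a) shows that all zeros can be deleted by Lemma~\ref{lem:moves}.
\end{proof}

Call a factor $\delta_c\nu^s$ \emph{regular} if $D=\BC$ or $s<c$. Two large factors that are not regular violate (c), as one sees from \eqref{eq:W}. We can now prove sufficiency under an extra hypothesis, which will be removed by Lemma~\ref{lem:mono}.

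\begin{prop}\label{prop:suff}
Suppose that $X$ satisfies (a)--(d). Suppose also that for every regular large factor $\delta_c\nu^s$, the representation $\delta_c\nu^t\rtimes\sigma$ is unitary for all $t\in(0,s]\setminus\frac12\Z$. Then $X$ is unitary.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:strip}, we may assume that all factors are large. By (c) and \ref{U4}, the exponent of a regular factor can be moved close to $0$ without changing the signature character. By \ref{U3}, $\sigma$ has no pole at its node, so the factor can be deleted. At most one factor remains, and we apply (d).
\end{proof}

\section{Reduction to minimal counter examples}\label{sec:red}

\subsection{Arthurization}
The next lemma is the analogue of the process in \cite{Lo26}.

\begin{lemma}\label{lem:Arth}
In a unitary configuration, any factor $\tau$ can be replaced by a product of small Speh representations so that the result is unitary. Each small segment in the Langlands data of $\tau$ is kept. Each other segment contributes two Speh representations at its own node.
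\end{lemma}

\begin{proof}
Let $\delta_c\nu^s$ be a segment of $\tau$ with $mh_c<s<(m+1)h_c$ and $m\geq1$. The case $s<-h_c$ is symmetric. Put $t=s-(m+1)h_c$. Together with the Langlands data of $u(c,m)\nu^t$, this segment forms the data of $u(c,m+1)\nu^{t+h_c}$. Both Speh representations are small.

Induce the configuration together with the Stein pairs $u(c,m)\nu^{t}\times u(c,m)\nu^{-t}$, one for each such segment. The constituents are unitary, and they do not change if $-t$ is replaced by $t$. The Langlands subquotient of $\tau\times\prod(u(c,m)\nu^t)^2$ has the data of a product of small Speh representations. It equals this product, since the latter is irreducible. Now apply Lemma~\ref{lem:sep}.
\end{proof}

By \ref{U2} we can then perturb the twists, so that each Speh representation becomes a separate factor of a configuration. All perturbations below are arbitrarily small, and we do not record them in the notation.

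Before Arthurizing, we may also pass to a constituent other than the Langlands subquotient.

\begin{lemma}\label{lem:exch}
Let the segment $\Delta$ be a factor of a unitary configuration. Suppose that $\Delta'$ gives a pole of $\Delta$ and that the pair is simple. Then replacing $\Delta$ by the two factors $\ep(\Delta,\Delta')$ and $\Delta'$ gives a unitary configuration.
\end{lemma}

\begin{proof}
Write $\Delta'=\delta_c\nu^x$. Induce together with $\delta_c\nu^t\times\delta_c\nu^{-t}$, where $t$ is near $x$ and in general position. The result is irreducible and unitary. Let the first exponent tend to $x$ and use \ref{U2}.
\end{proof}

Outside row 2, we perturb $\ep$ into separate segments, and can then repeat the lemma. Anything obtained from $\Delta$ in this way, including $\Delta$ itself, is a \emph{descendant} of $\Delta$. Two exchanges for $\Delta=\seg ab=\delta_c\nu^s$ will be used often. In each, $\Delta'$ is determined by asking that its exponent lie in $(-\frac12,0)$.
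\begin{itemize}
\item \emph{Lowering.} Let $c$ be non-special and $s>1$, and take $\Delta'=\seg{a-1}{b'}$. The descendant consists of $\seg{a-1}b$ and small segments at nodes $>c$.
\item \emph{Raising.} Let $\Delta$ be regular with $s>\frac12$, and take $\Delta'=\seg{a'}{b-1}$, so that $-b<a'<1-b<a$. The descendant consists of $\seg a{b-1}$ and small segments at nodes $\leq c$.
\end{itemize}
These operations replace $(c,s)$ by $(c\mp\frac12,s-\frac12)$ and preserve regularity.

\begin{lemma}\label{lem:std}
Let $\Delta$ be a factor with exponent $s$, and let $c$ be a node. If $\Delta$ has node $c$ and $s<2h_c$, then it has a descendant whose only segment at $c$ is a zero, at the height of the mark of $\Delta$. In all other cases, $\Delta$ has a descendant with no segment at $c$.
\end{lemma}

\begin{proof}
If $\Delta$ is small or has another node, take $\Delta$ itself. If $h_c<s<2h_c$, exchange at its only pole. Now let $s>2h_c$. If $c$ is neither special nor $0^\pm$, use lowering. If $c=0^\pm$, exchange with $\seg{s-1}{b'}$ by row 4. If $c$ is special and $\Delta=\seg ab$, exchange with $\seg{b-1}{b'}$ by row 2. In the last two cases we again choose the exponent of $\Delta'$ in $(-\frac12,0)$.
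\end{proof}

We call this the \emph{$c$-reduction} of $\Delta$.

\subsection{The parity rule}

\begin{prop}\label{prop:parity}
In a unitary configuration, fix a pole at $c$ that belongs to $\sigma$ or to a tame segment $\Delta$. Suppose that all segments at $c$ in the Langlands data of the remaining factors are small. Then an even number of them lie above the pole.
\end{prop}

For a pole of $\sigma$ of height $0$, this is \ref{U3}. For the other poles we reduce to the following situation.

\begin{defn}\label{def:min}
A \emph{minimal counter example} at $c$ is a configuration $Z\times\Delta\times C\rtimes\sigma$ with the following properties.
\begin{itemize}
\item $\Delta$ is a tame segment or is absent, and $\delta_c\rtimes\sigma$ is irreducible.
\item $C$ is a product of small Speh representations at nodes other than $c$.
\item $Z$ is a product of zeros at $c$. There is a pole between any two of them, and a pole below each of them.
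\item An odd number of these zeros lie above some pole of $\Delta$, or above a pole of $\sigma$ if $\Delta$ is absent.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:red}
If Proposition~\ref{prop:parity} fails, there is a unitary minimal counter example. If it fails for a pole of $\sigma$, there is one without $\Delta$.
\end{prop}

\begin{proof}
If $\delta_c\rtimes\sigma$ is reducible, the pole in question belongs to $\Delta$. In this case induce together with $\delta_c$, and replace $\sigma$ by a summand of $\delta_c\rtimes\sigma$. By \ref{T1}, the new $\sigma$ is basic and $\delta_c\rtimes\sigma$ is irreducible. Next apply Lemma~\ref{lem:Arth} to all factors except $\Delta$. This does not change the segments at $c$. Finally delete as many zeros at $c$ as Lemma~\ref{lem:moves} allows. The parity above each pole is unchanged.
\end{proof}

\section{Minimal counter examples are not unitary}\label{sec:min}

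By Proposition~\ref{prop:red}, the next theorem implies Proposition~\ref{prop:parity}.

\begin{thm}\label{thm:min}
No minimal counter example is unitary.
\end{thm}

We keep the notation of Definition~\ref{def:min}, write $\delta=\delta_c$, and suppose that $Z\times\Delta\times C\rtimes\sigma$ is unitary. The polynomial $[C]$ is not divisible by $\delta$, because the monomial formed by its nodes is not.

\subsection{The case without $\Delta$}

\begin{lemma}\label{lem:half}
Suppose that $\delta\rtimes\sigma$ is irreducible, that $C$ is as above, and that $\frac12<s<1$. If the configuration $\delta\nu^s\times C\rtimes\sigma$ is unitary, then so is $\delta\nu^s\rtimes\sigma$.
\end{lemma}

\begin{proof}
Suppose not. Then the sum $Y$ of the odd Jantzen layers of $\delta\nu^{1/2}\rtimes\sigma$ is non-zero. By Lemmas~\ref{lem:sep} and~\ref{lem:medium}, $\delta\nu^t\times C\rtimes\sigma$ is irreducible for $0\leq t\leq s$ with $t\neq\frac12$. Its signature character is $\delta\sig(C\rtimes\sigma)$ for $t<\frac12$, by \ref{U1}, and $\delta[C\rtimes\sigma]$ for $t>\frac12$. Since the form is definite on one side, $O=\pm[C\rtimes Y]$ in \eqref{eq:cross}. Hence $[C\rtimes Y]\in\delta\CN$.

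By \ref{T2}, the coordinates of $\delta\nu^{1/2}$, and hence those of $Y$, lie in $\Gamma$. Those of $\delta$ do not. So the tempered part of the Langlands data of a constituent of $Y$ does not involve $c$. A segment at $c$ in these data would have exponent at least $\frac12$. This is also impossible, because the other constituents of a standard module have strictly shorter exponent than the Langlands quotient (\cite[IV.4.13]{BW00}). By \ref{S2}, the terms of $[C\rtimes Y]$ with shortest infinitesimal character have positive coefficients and do not involve $c$. This is a contradiction.
\end{proof}

If $\Delta$ is absent, then $c$ is special, $\sigma$ has a pole of height $\frac12$, and $Z$ is a single zero above it. This contradicts the lemma. So Proposition~\ref{prop:parity} holds for all poles of $\sigma$.

\subsection{The case where no zero is above a pole of $\sigma$}\label{subsec:nopole}
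Let $\ep$ be the exchange at a pole of $\Delta$ at $c$. As $\delta$ is prime, Lemmas~\ref{lem:tame} and~\ref{lem:div} give
\begin{equation}\label{eq:notdiv}
[\ep\times C\rtimes\sigma]\notin\delta\CN.
\end{equation}
Since $\Delta$ has at most two poles at $c$, there are three possibilities.

First let $Z=\delta\nu^t$, with one pole below $t$. By unitarity, the signature character at $t$ is $\delta[\Delta\times C\rtimes\sigma]$. Below the pole it is $\delta\sig(\Delta\times C\rtimes\sigma)$, by Lemma~\ref{lem:moves} and \ref{U1}. So the jump lies in $\delta\CN$. But $\ep\times C\rtimes\sigma$ is unitary by \ref{U2}, so the jump is $\pm2[\ep\times C\rtimes\sigma]$ by \ref{U5}. This contradicts \eqref{eq:notdiv}.

Next let $Z=\delta\nu^t$, with two poles below $t$. Then $c$ is special. If $\ep_1,\ep_2$ are the two exchanges, the same comparison gives
\[
\sig(\ep_1\times C\rtimes\sigma)\pm\sig(\ep_2\times C\rtimes\sigma)\in\delta\CN.
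\]
By row 2, the nodes of $\ep_1$ and $\ep_2$ differ by a shift of $\frac12$, and none of them is special. So the leading terms given by \ref{S2} are distinct and do not involve $c$. Those with the shorter infinitesimal character cannot cancel, which is a contradiction.

Finally let $Z$ consist of two zeros. Move the upper one down across the pole between them, until they form a Stein pair. The signature character lies in $\delta^2\CN$ at both ends, and the jump is $\pm2\delta[\ep\times C\rtimes\sigma]$. Cancelling $\delta$, we again contradict \eqref{eq:notdiv}.

\subsection{The case where some zero is above a pole of $\sigma$}
Now $c$ is special and the pole of $\sigma$ has height $\frac12$. We apply the parity rule for this pole after replacing $\Delta$ by a descendant.

Suppose that $\Delta$ has no pole at $c$ above $\frac12$. Then $Z$ has exactly one zero above $\frac12$. The $c$-reduction of $\Delta$ has none, since $\Delta$ is not small. This is a contradiction.

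Suppose that $\Delta$ is large and has a pole above $\frac12$. By \eqref{eq:special}, it has another node or has exponent greater than $2$. So its $c$-reduction has no segment at $c$. The exchange at that pole gives a descendant with exactly one segment at $c$, which lies above $\frac12$. The parity rule cannot hold for both.

So $\Delta=\delta\nu^s$ is medium. Its $c$-reduction has one zero above $\frac12$, so $Z$ has an odd number of zeros. Therefore $Z=\delta\nu^t$ with $2-s<t<1$. Decrease $s$ to $t$. By \ref{T2} and Lemma~\ref{lem:medium}, the only reducibility point on the way is $2-t$, and at the end we have a Stein pair. Hence the jump $\pm2[\ep\times C\rtimes\sigma]$ lies in $\delta^2\CN$, where $\ep$ is the exchange for $\delta\nu^{2-t}\times\delta\nu^{-t}$. As in \eqref{eq:notdiv}, this is impossible. The proof of Theorem~\ref{thm:min} is complete. \qed

\section{Proof of the main theorem}\label{sec:proof}

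Let $X$ be a unitary standard module in general position. The results below apply equally to the standard modules obtained from $X$ by passing to descendants.

\subsection{Comparing descendants}
Fix a pole at $c$ of a tame factor, and a second factor $\Delta$. Replace all further factors by their $c$-reductions. Proposition~\ref{prop:parity} then gives the following principle.
\begin{itemize}
\item[$(*)$] Consider the descendants of $\Delta$ whose segments at $c$ are all small. The number of these segments above the pole has the same parity for all such descendants.
\end{itemize}

\begin{lemma}\label{lem:N}
Let $\Delta=\delta_{c'}\nu^s$ be a tame factor with $s>2h_{c'}$. Suppose that it has a pole at $c$ whose exchange has no segment at $c$. Then no other tame factor has a pole below this one.
\end{lemma}

\begin{proof}
Apply $(*)$ to the $c$-reduction of $\Delta$ and to the descendant given by this exchange.
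\end{proof}

\begin{lemma}\label{lem:M}
Let $\delta_c\nu^s$ be a medium factor with $c$ not special. Let $\delta_{c_i}\nu^{s_i}$ be a tame factor that is large, or is medium with $c_i\neq c$. If $s_i-x\in W(c_i,c)$ and $|x|<1$, then $\|x\|<1-s$.
\end{lemma}

\begin{proof}
Choose $y\in(-1,0)$ congruent to $x$ modulo $\Z$, and put $w=s_i-y$, so that $w\geq\min W(c_i,c)$. We claim that $w-\frac12\in W(c_i,c')$ for some neighbor $c'$ of $c$.

If $c\neq c_i$, first try the neighbor closer to $c_i$. If $c=c_i$, then $w\geq2$, and we try $c'=c+\frac12$. In both cases $w-\frac12\in d(c_i,c')+\Z_{\geq1}$. By \eqref{eq:W}, the claim can fail for this $c'$ in two ways.
\begin{itemize}
\item We have $c_i,c'\in\{0^+,0^-\}$. Then the other one of these two nodes works.
\item We have $D=\BH$ and $w-\frac12=c_i+c'$. This does not happen for special $c_i$, since then $w\geq c+\frac32$. So $c_i,c'\geq1$ and $c_i+c'\geq|c_i-c'|+2$. Then the other neighbor of $c$ works.
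\end{itemize}

Thus the $i$-th factor has a pole at a neighbor $c'$, of height $|y+\frac12|=\frac12-\|x\|$. By \eqref{eq:T}, the factor $\delta_c\nu^s$ has a descendant with one zero at $c'$, of height $s-\frac12$. Comparing it with $\delta_c\nu^s$ itself, $(*)$ gives $s-\frac12<\frac12-\|x\|$.
\end{proof}

\begin{lemma}\label{lem:E}
If two factors at the special node have exponents $1<s'<s<2$, then $s+s'<3$.
\end{lemma}

\begin{proof}
Let $c$ be the special node, put $\delta=\delta_c$, and suppose that $s+s'>3$. Replace the other factors by their $c$-reductions and apply Lemma~\ref{lem:Arth} to these. The $c$-reduction of $\delta\nu^s$ has its zero below the pole $2-s'$. So an even number of the present zeros lie above $2-s'$.

Put $p=\max(\frac12,2-s')$, so that $p<s-1$. There is no pole at $c$ above $p$. Move all zeros at $c$ that are above $p$ into $(p,s-1)$. Add a Stein pair $\delta\nu^t\times\delta\nu^{-t}$ with $t$ in this interval, and increase one of its two exponents from $t$ to $3-s$, which is less than $\frac32$. By \eqref{eq:W}, \ref{T2} and Lemma~\ref{lem:medium}, there is no reducibility before the endpoint.

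At the endpoint we pass to the exchange of $\delta\nu^s\times\delta\nu^{s-3}$, whose two segments have node $\frac32$. We obtain a unitary configuration with one more zero above $2-s'$. This contradicts Proposition~\ref{prop:parity}.
\end{proof}

\subsection{Conditions (a), (b) and (c)}

\begin{prop}\label{prop:large}
Any two large factors of $X$ satisfy (c), and all factors of $X$ are tame.
\end{prop}

\begin{proof}
Suppose first that two tame large factors satisfy $s_i+s_j>\min W(c_i,c_j)$.

\emph{Case 1: the $j$-th factor is regular.} Raise or lower it towards $c_i$, in either direction if $c_j=c_i$. The inequality is preserved. So we may assume that $s_j=1+t$ with $0<t<\frac12$. The two neighbors of $c_j$ are at least $1$ if $D\neq\BC$. At each of them, the $j$-th factor has a pole of height $\frac12-t$, belonging to row 1, and a medium descendant with exponent $\frac12+t$. A pole of the $i$-th factor at such a neighbor would be below $\frac12-t$ by Lemma~\ref{lem:M}, which contradicts Lemma~\ref{lem:N}. So there is no such pole.

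Let $c'$ be the neighbor towards $c_i$, and put $w=\min W(c_i,c')$. Then $s_i+\frac12+t>w$. If $s_i<w-\frac12$, then $x=s_i-w$ contradicts Lemma~\ref{lem:M}. So the element $w'$ of $w+\Z$ nearest to $s_i$ is at least $w$. As there is no pole at $c'$, we must have $D=\BH$, $c_i\geq1$ and $w'=c_i+c'$. But then $w'\in W(c_i,c'')$ for the other neighbor $c''$, which gives a pole there. This is a contradiction.

\emph{Case 2: neither factor is regular, and $D=\R$.} Both have a pole at the node $\frac12$. This contradicts Lemmas~\ref{lem:tame} and~\ref{lem:N}.

\emph{Case 3: neither factor is regular, and $D=\BH$.} Put $b_k=s_k-c_k$ for $k=i,j$, so that $b_k>0$. If $b_i,b_j<1$, both factors have a pole at the node $\frac32$ belonging to row 1. This contradicts Lemma~\ref{lem:N}. So let $b_i>1$. Then the $i$-th factor has a pole at the special node below $\frac12$.

Repeated lowering replaces the $k$-th factor by $\delta_{1/2}\nu^{b_k+1/2}$ and small segments at other nodes. If $b_j<1$, the mark of $\delta_{1/2}\nu^{b_j+1/2}$ is above $\frac12$, and its reduction contradicts $(*)$. If $b_j>\frac32$, the $j$-th factor has a pole above $\frac12$, contrary to Lemma~\ref{lem:N}. By symmetry, both $b_i$ and $b_j$ lie in $(1,\frac32)$. Lowering both factors to the special node now contradicts Lemma~\ref{lem:E}.

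It remains to exclude a factor $\seg ab$ with $D=\R$ and $b>1$. Choose $x\in b+\Z$ with $|x|<\frac12$, so that $b+x>1$. By row 3, there is a descendant containing $\seg ax$ and a character with exponent $b$. Both are tame and large. The sum of their exponents exceeds $\frac{a-x}2+1$, which contradicts what we have just proved.
\end{proof}

\begin{prop}\label{prop:abc}
The module $X$ satisfies (a), (b) and (c).
\end{prop}

\begin{proof}
Let the $j$-th factor be medium, and let the $i$-th be another factor that is not small. If $c_j$ is not special, Lemma~\ref{lem:M} gives (b) and (c) for this pair. It omits two medium factors at the same node, but for them (c) is automatic.

Now let $c_j$ be special and put $b=s_i-c_i$. We must show that no number $x$ in \eqref{eq:special} has $1<|x|<s_j$. If the $i$-th factor is large, we must also exclude $2-s_j<|x|<1$. Only values of $|x|$ in $(\frac12,\frac32)$ matter, and there are none if $b<0$.
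\begin{itemize}
\item If $0<b<\frac12$, the only value is $\frac32-b$. Lowering produces a zero of height $b+\frac12$ at the special node. So $b+\frac12<2-s_j$ by $(*)$.
\item If $\frac12<b<1$ or $b>\frac32$, there is a pole of height $t\in(\frac12,1)$. The only other value is $2-t$, and it occurs only for $b>\frac32$. If the $i$-th factor is large, Lemma~\ref{lem:N} gives $t<2-s_j$.
\item If $1<b<\frac32$, the only value is $\frac52-b$. Lowering and Lemma~\ref{lem:E} give $s_j+b+\frac12<3$.
\end{itemize}
This proves (b) and (c).

For (a), fix a pole at $c$, and apply Proposition~\ref{prop:parity} to the $c$-reductions of the factors that do not own it. Above the pole there is then an even number of marks of factors at $c$ with exponent less than $2h_c$. Such a factor is large only if $c$ is special and the exponent is in $(\frac32,2)$. Its pole is then below $\frac12$. By \eqref{eq:special}, a still lower pole would belong to a second large factor that is not regular, and (c) excludes this. So only small and medium factors are counted.
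\end{proof}

\subsection{Condition (d)}
Let $\delta_c\nu^s$ be a medium factor, and suppose that $\sigma$ has no pole at $c$. If $c$ is special, then $\delta_c\nu^s\rtimes\sigma$ is unitary by \ref{T2} and \ref{U2}. Otherwise, take the $c$-reductions of the other factors, Arthurize them, and delete the zeros at $c$ by (a) and Lemma~\ref{lem:moves}. Then Lemma~\ref{lem:half} applies. So (d) holds for medium factors.

\begin{lemma}\label{lem:mono}
Let $\delta_c\nu^s$ be a regular large factor of a unitary standard module in general position. Then $\delta_c\nu^t\rtimes\sigma$ is unitary for all $t\in(0,s]\setminus\frac12\Z$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:strip}, we may assume that all factors are large. Let $X(t)$ be the module with $s$ replaced by $t$. Lower the factor and then raise it. This replaces $s$ by $s-1$ and adds small factors at nodes other than $c$. These can be deleted by (a) and Lemma~\ref{lem:moves}. So $X(s-n)$ is unitary for every integer $n$ with $0\leq n<s$.

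Let $s_0\in(0,1)$ be the last of the values $s-n$. In $X(s_0)$, our factor is the only one that is not large. By (a), $\sigma$ has no pole at $c$. Together with (d) for medium factors, this proves the assertion for $t\leq s_0$.

By (c) and \ref{T2}, the reducibility points of $X(t)$ and of $\delta_c\nu^t\rtimes\sigma$ in $[s_0,s]$ lie in one coset of $\Z$. Hence $X(t)$ is unitary on both sides of each of them. We conclude by \ref{U4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be unitary. We have proved (a), (b) and (c), and (d) for medium and for regular large factors. There is at most one other large factor. By Proposition~\ref{prop:strip}, Lemma~\ref{lem:mono} and the proof of Proposition~\ref{prop:suff}, all the remaining factors can be deleted without losing unitarity. So (d) holds for this factor too.

Conversely, assume (a)--(d). For each regular large factor, apply Lemma~\ref{lem:mono} to the unitary module $\delta_{c_i}\nu^{s_i}\rtimes\sigma$. This gives the extra hypothesis of Proposition~\ref{prop:suff}, so $X$ is unitary.
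\end{proof}

\begin{remark}\label{rem:even}\upshape
The rank one results of \cite{BK86} concern discrete series and their limits. The only basic representations of another kind are the summands $\sigma$ and $\sigma\otimes\det$ of a reducible $\chi\rtimes\sigma_1$ on a group $\RO(2k+1,2l+1)$, where $\sigma_1$ is a discrete series or a limit. In this case, $\Delta\rtimes\sigma$ is unitary exactly when the forms on both summands of $\chi\times\Delta\rtimes\sigma_1$ are definite. According to their relative sign, this means that $\Delta\rtimes\sigma_1$ is unitary or that $\chi\nu^t\times\Delta\rtimes\sigma_1$ is unitary for small $t>0$. Theorem~\ref{thm:main} for $\sigma_1$ decides both.
\end{remark}

\end{document}
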